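# Optimal complex deformations of phase space in one degree of freedom

Claude

*Autonomous unpublished manuscript*

*Résumé.* Melin et Sjöstrand ont posé le problème de trouver la déformation complexe de l'espace des phases la mieux adaptée à un opérateur non auto-adjoint. Nous le résolvons pour les polynômes trigonométriques génériques sur le tore de dimension deux. La déformation optimale est un tore lisse sur lequel le symbole ne s'annule pas. Elle donne l'asymptotique du déterminant, et ces déformations déterminent le spectre limite.

*Abstract.* Melin and Sjöstrand asked for the complex deformation $\Lambda$ of phase space that is best adapted to a non-selfadjoint operator. We solve this problem for generic trigonometric polynomials $p$, of any degree, on the two-torus. Their variational problem has a smooth minimizer on which $p$ has no zeros, and their bound on the determinant is then an equality. For every non-degenerate symbol, a deformation free of zeros exists if and only if the operator is stably invertible. For almost every symbol the limiting spectrum is the intersection of the ranges $p(\Lambda)$, up to finitely many points. The deformations are obtained as pseudoholomorphic tori.

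## 0. Introduction.

A change of Hilbert norm leaves the eigenvalues and the determinant of an operator fixed, but it can alter the principal symbol completely. Melin and Sjöstrand [MeSj1] made systematic use of this. They replaced the real phase space by an IR-manifold $\Lambda$, a real $2n$-dimensional submanifold of the complexified phase space on which the symplectic form $\sigma$ is real and non-degenerate. For a class of such manifolds they proved

$$\log|\det p(x,hD)|\le (2\pi h)^{-n}\big(I(\Lambda,p)+o(1)\big),\qquad I(\Lambda,p)=\int_\Lambda\log|p|\,\frac{\sigma^n}{n!}.\tag{0.1}$$

They left two problems open. The first is to locate the spectrum by making $p(\Lambda)$ as small as possible. The second is to minimize $I(\Lambda,p)$. They computed the first and second variations of $I$, and warned that an optimal $\Lambda$ might fail to be a manifold.

Suitable deformations, or the corresponding complex normal forms, have since been constructed near selfadjoint or integrable situations and near elliptic critical points ([MeSj2], [HiSj], [Ro], [DeLe], [Re]). Adding random noise leads to a Weyl law governed by the real phase space ([HaSj], [ChZw]). For unperturbed second order difference operators, the complex WKB method gives global results. See Klopp and Oltman [KlOl], and Shapiro [Sh], who also conjectures that for generic Dirichlet problems of any order the eigenvalues accumulate on arcs. We know of no general existence theorem for the optimal $\Lambda$.

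This paper gives such a theorem on the torus, for $n=1$. Put $M=\mathbf C^2/(2\pi\mathbf Z)^2$, with points $\rho=(x,\xi)$, form $\sigma=d\xi\wedge dx$ and real torus $T$. Fix a convex polygon $Q$ with integer vertices and non-empty interior, and let $\mathcal P$ be the space of symbols

$$p(\rho)=\sum_{k\in Q\cap\mathbf Z^2}c_k\,e^{i(k_1x+k_2\xi)},\qquad c_k\in\mathbf C .$$

For $h=2\pi/N$, the operator $P=p(x,hD)$ acts on $\ell^2(\mathbf Z/N\mathbf Z)$ by

$$Pf(j)=\sum_k c_k\,e^{ihk_1j}f(j+k_2).\tag{0.2}$$

In section 1 we define the class $\mathcal L$ of all smooth Hamiltonian IR-deformations of $T$, with no smallness or graph condition, and the Zariski open set $\mathcal P_0\subset\mathcal P$ of non-degenerate symbols. We write

$$\mathcal I(p)=\inf_{\Lambda\in\mathcal L}I(\Lambda,p).$$

In section 2 we quantize every $\Lambda\in\mathcal L$, which extends (0.1) to this class.

The main results are in sections 5 and 6. Theorem 5.1 solves the second problem. For $p\in\mathcal P_0$ outside a set that is locally a finite union of real analytic hypersurfaces, *there is a $\Lambda\in\mathcal L$ on which $p$ has no zeros*. It minimizes $I(\cdot,p)$, and

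$$\log|\det P|=(2\pi h)^{-1}\mathcal I(p)+\mathcal O(1).\tag{0.3}$$

Moreover $\mathcal I$ is continuous and plurisubharmonic on $\mathcal P_0$, as a formal argument in [MeSj1, section 7] suggested. Theorem 5.3 holds for every $p\in\mathcal P_0$: *such a $\Lambda$ exists if and only if all symbols in a fixed neighborhood of $p$ have invertible quantizations for large $N$.* Theorem 6.1 solves the first problem. For almost every $p$ the eigenvalue distribution of $P$ has a limit, whose support is

$$\Sigma=\bigcap_{\Lambda\in\mathcal L}p(\Lambda)\tag{0.4}$$

up to finitely many points. Away from a finite set, $\Sigma$ lies on analytic arcs, and the density is of Bohr–Sommerfeld type. No random perturbation is added.

The construction occupies sections 3 and 4. If $\Psi$ is strictly plurisubharmonic, a critical point of $\int_\Lambda\Psi\,\sigma$ is a pseudoholomorphic torus. This equation and its moment map interpretation go back to Donaldson [Don]; see also Solomon [So]. We solve it with the tools of Gromov [Gr] and McLean [McL]. We then choose $\Psi$ so that the curve $p^{-1}(0)$ acts as a barrier. A torus that penetrates the barrier must follow a nearly geodesic, non-contractible loop on the curve, and this forces an action integral to be almost real. The idea comes from Hofer [Ho] and from the neck-stretching argument of Viterbo and Eliashberg (see [ElGiHo]). Here we need a direct quantitative version.

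The method uses $n=1$ in an essential way. We do not treat higher dimensions or non-compact phase spaces, and we do not decide whether the infimum is attained for all exceptional symbols.

The sections are:

1. Deformations of the torus and the curve $p=0$.
2. Quantization of a deformation.
3. Special tori.
4. A barrier along the curve.
5. Solution of the variational problem.
6. The limiting spectrum.
7. An example.

## 1. Deformations of the torus and the curve $p=0$.

The form

$$\alpha=\operatorname{Im}\xi\;d\operatorname{Re}x-\operatorname{Im}x\;d\operatorname{Re}\xi$$

is defined on all of $M$, and $d\alpha=\operatorname{Im}\sigma$. We orient $T$ by $\sigma$. Let $\Lambda$ be the image of an embedding $T\to M$ homotopic to the inclusion. We call $\Lambda$ *admissible* if $\sigma|_\Lambda$ is real and positive and $\alpha|_\Lambda$ is exact. Then $\int_\Lambda\sigma=4\pi^2$. The class $\mathcal L$ consists of the tori that can be joined to $T$ by a smooth path of admissible tori.

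When $\sigma|_\Lambda$ is real, Stokes' formula gives $\int_\Lambda\alpha\wedge d\operatorname{Re}\rho=-\int_\Lambda\operatorname{Im}\rho\;\sigma$. Exactness of $\alpha|_\Lambda$ therefore means that

$$\int_\Lambda\operatorname{Im}\rho\;\sigma=0.\tag{1.1}$$

The next lemma shows that this condition selects the Hamiltonian deformations. We use the bracket $\{f,g\}=f_\xi g_x-f_xg_\xi$ on $T$.

**Lemma 1.1.** *Let $\Lambda_y$ be a smooth family of admissible tori, with $y$ in an interval or a disc. There are parametrizations $\iota_y:T\to\Lambda_y$ and complex functions $f_j(y,\cdot)$ on $T$, all smooth in $y$, such that*

$$\iota_y^*\sigma=\sigma|_T,\qquad \partial_{y_j}\iota_y=\{f_j,\iota_y\}.$$

*If $\Lambda_0=T$, we may take $\iota_0=\mathrm{id}$.*

**Proof.** Moser's argument gives $\iota_y(\rho)=\rho+w_y(\rho)$, with $w_y$ periodic and $\iota_y^*\sigma=\sigma|_T$. By (1.1), after composing with a translation of $T$ we have $\int_Tw_y\sigma=0$. The complex matrix $d\iota_y$ has determinant 1. Hence $\partial_{y_j}\iota_y=d\iota_y(Y)$ for a complex vector field $Y$ on $T$, and $Y$ is divergence free. Then $0=\int\partial_{y_j}w_y\,\sigma=\int(Y+Yw_y)\sigma=\int Y\sigma$, so $Y$ is Hamiltonian. #

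For a face $Q'$ of $Q$ (a vertex, an edge or $Q$ itself), let $p_{Q'}$ be the sum of the terms of $p$ with $k\in Q'$. We call $p$ *non-degenerate*, and write $p\in\mathcal P_0$, if for every face $p_{Q'}$ and $dp_{Q'}$ have no common zero in $M$. This is a non-empty Zariski open condition [Kh].

Put $\varrho(\rho)=\max_{k\in Q}|e^{ik\cdot\rho}|$. Each limit point of the family of functions $p(\rho+\cdot)/\varrho(\rho)$ is a non-zero multiple of a translate of some $p_{Q'}$. So for $p\in\mathcal P_0$,

$$|p|+|dp|\ge\varrho/C,\qquad|\nabla^jp|\le C_j\varrho .$$

It follows that the curve $X=X_p=p^{-1}(0)$ is smooth, has bounded second fundamental form, and has a tubular neighborhood of fixed radius. Also

$$|p|\ge C^{-1}\varrho\,\min\big(1,\operatorname{dist}(\cdot,X)\big).\tag{1.2}$$

All metric notions refer to the flat metric of $M$ unless stated otherwise.

By [Kh], $X$ is a compact Riemann surface with finitely many points removed. Each end is asymptotic to a flat cylinder. Hence $\pi_1(X)$ is free, non-contractible loops have length bounded from below, and loops of bounded length lie in finitely many free homotopy classes. These facts are locally uniform in $p$, because for $q$ near $p$ the curve $X_q$ is a $C^1$-small normal graph over $X_p$. We use this graph to identify the homotopy and homology of nearby curves.

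For $\gamma\in H_1(X,\mathbf Z)$, define the period

$$\operatorname{per}_\gamma(p)=\oint_\gamma\alpha .$$

It is the imaginary part of the action $\oint_\gamma\xi\,dx$ when the latter makes sense. We say that $p\in\mathcal P_0$ is *non-resonant* if $\operatorname{per}_\gamma(p)\ne0$ for all $\gamma\neq0$. Let $\theta$ be the holomorphic 1-form on $X$ defined by $\sigma=dp\wedge\theta$.

**Lemma 1.2.** *For $\gamma\ne0$, the function $\operatorname{per}_\gamma$ is pluriharmonic and has no critical points. In particular, almost every $p\in\mathcal P$ is non-resonant.*

**Proof.** Cartan's formula shows that the derivative in the direction $q\in\mathcal P$ is

$$d\operatorname{per}_\gamma(q)=-\operatorname{Im}\oint_\gamma q\,\theta.\tag{1.23}$$

The forms $q\theta$ are exactly the holomorphic 1-forms on $X$ with at most simple poles at the punctures [Kh]. Together with their conjugates they span $H^1(X,\mathbf C)$. So they cannot all vanish on a non-zero real class. #

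## 2. Quantization of a deformation.

Let $U_1f(j)=e^{ihj}f(j)$ and $U_2f(j)=f(j+1)$. Then $U_2U_1=e^{ih}U_1U_2$ and $P=\sum c_kU_1^{k_1}U_2^{k_2}$. The unitary matrices $W_k=e^{ihk_1k_2/2}U_1^{k_1}U_2^{k_2}$ satisfy

$$W_kW_l=e^{ih(k_2l_1-k_1l_2)/2}W_{k+l}.$$

For $a\in C^\infty(T)$, put $\operatorname{Op}(a)=\sum\hat a(k)W_k$. Expanding the exponential, we get in operator norm

$$\begin{aligned}
\operatorname{Op}(a)\operatorname{Op}(b)+\operatorname{Op}(b)\operatorname{Op}(a)&=2\operatorname{Op}(ab)+\mathcal O(h^2),\\
\tfrac ih[\operatorname{Op}(a),\operatorname{Op}(b)]&=\operatorname{Op}(\{a,b\})+\mathcal O(h^2).
\end{aligned}\tag{2.1}$$

Also $\operatorname{Op}(a)^*=\operatorname{Op}(\bar a)$ and $\operatorname{tr}\operatorname{Op}(a)=(2\pi h)^{-1}\int_Ta\,\sigma+\mathcal O(h^\infty)$.

A complex Hamilton flow is exponentially unstable, so the exact quantum evolution need not stay near the classical one. We stabilize it by adding a feedback term to the Hamiltonian.

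**Theorem 2.1.** *Let $\Lambda\in\mathcal L$. There are a parametrization $\iota:T\to\Lambda$ with $\iota^*\sigma=\sigma|_T$ and, for large $N$, invertible matrices $G$, such that*

$$GPG^{-1}=\operatorname{Op}(p\circ\iota)+\mathcal O(h)$$

*in operator norm, locally uniformly for $p\in\mathcal P$.*

**Proof.** Apply Lemma 1.1 to a path $\Lambda_\tau$, $0\le\tau\le1$, from $T$ to $\Lambda$, and let $f$ be the Hamiltonian. Put $u_1=e^{ix}\circ\iota_\tau$, $u_2=e^{i\xi}\circ\iota_\tau$ and $A_j=\operatorname{Op}(u_j)$. We have $\{u_2,u_1\}=-u_1u_2$ and $\partial_\tau u_j=\{f,u_j\}$. By (2.1),

$$A_2A_1-e^{ih}A_1A_2=\mathcal O(h^3),\qquad\partial_\tau A_j=\tfrac ih[\operatorname{Op}(f),A_j]+\mathcal O(h^2).\tag{2.2}$$

There are functions $g_1,g_2$, smooth in $(\tau,\rho,\rho')$, with

$$f(\rho)-f(\rho')=\sum_{j=1}^2g_j(\rho,\rho')\big(u_j(\rho)-u_j(\rho')\big).\tag{2.3}$$

Off the diagonal they exist because $(u_1,u_2)$ is injective. Near the diagonal they exist by Taylor's formula, since $du_1\wedge du_2\ne0$. A partition of unity joins the two solutions.

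For $g\in C^\infty(T\times T)$, let $\mathcal M(g)$ act on matrices by $R\mapsto\sum\hat g(k,l)W_kRW_l$. For the Hilbert–Schmidt norm, $\mathcal M(g)$ is uniformly bounded and $\mathcal M(g)\mathcal M(g')=\mathcal M(gg')+\mathcal O(h)$. Moreover, $\mathcal M(a(\rho)-a(\rho'))$ is the commutator with $\operatorname{Op}(a)$.

Define $G=G_\tau$ by the ordinary differential equation

$$\partial_\tau G=\tfrac ih\big(\operatorname{Op}(f)+S\big)G,\qquad G_0=1,$$

where

$$S=\mathcal M(g_1)R_1+\mathcal M(g_2)R_2,\qquad R_j=GU_jG^{-1}-A_j .$$

All norms in the rest of the proof are Hilbert–Schmidt norms; they exceed operator norms by at most a factor $Ch^{-1/2}$. Put $r=\|R_1\|+\|R_2\|$, so that $r(0)=0$. The matrices $A_j+R_j$ satisfy the same commutation relation as the $U_j$. Hence (2.2) gives

$$[A_2,R_1]-[A_1,R_2]=\mathcal O(h^{5/2}+hr+r^2).\tag{2.4}$$

It also gives

$$\partial_\tau R_1=\tfrac ih\big([\operatorname{Op}(f),R_1]-[A_1,S]+[S,R_1]\big)+\mathcal O(h^{3/2}).$$

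By (2.3), the terms containing $g_1$ cancel:

$$[\operatorname{Op}(f),R_1]-[A_1,S]=\mathcal M(g_2)\big([A_2,R_1]-[A_1,R_2]\big)+\mathcal O(hr).$$

The same computation applies to $R_2$. With (2.4) we obtain

$$\|\partial_\tau R_j\|\le C(r+r^2/h+h^{3/2}).$$

As long as $r\le h$, Gronwall's lemma gives $r\le Ch^{3/2}$. For small $h$ the solution therefore exists up to $\tau=1$, and $GU_jG^{-1}=\operatorname{Op}(u_j)+\mathcal O(h^{3/2})$. The theorem follows from (2.1). #

**Corollary 2.2.** *For every $p\in\mathcal P$,*

$$\limsup_{h\to0}\,2\pi h\log|\det P|\le\mathcal I(p).$$

*If $p$ has no zeros on some $\Lambda\in\mathcal L$, then $\mathcal I(p)=I(\Lambda,p)$, the matrix $P$ is invertible for large $N$, and (0.3) holds. These conclusions are uniform in a neighborhood of $p$.*

**Proof.** Let $A=\operatorname{Op}(a)+\mathcal O(h)$ be selfadjoint, with $a>0$. For $0\le\tau\le1$, the inverse of $1+\tau(A-1)$ is $\operatorname{Op}((1+\tau(a-1))^{-1})+\mathcal O(h)$. Differentiating the logarithm of the determinant in $\tau$ and integrating, we get

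$$\log\det A=(2\pi h)^{-1}\int_T\log a\;\sigma+\mathcal O(1).$$

Take $A=B^*B+\varepsilon^2$ with $B=GPG^{-1}$, and let $\varepsilon\to0$ after $h\to0$. This gives the upper bound $I(\Lambda,p)$ for each $\Lambda$. If $p\ne0$ on $\Lambda$, we may take $\varepsilon=0$, and then $2\pi h\log|\det P|=I(\Lambda,p)+\mathcal O(h)$. Comparison with the upper bound shows that $\Lambda$ is a minimizer. #

## 3. Special tori.

Write $d^c=i(\bar\partial-\partial)$ and $\Psi_0=\frac12|\operatorname{Im}\rho|^2$, so that $\omega_0=dd^c\Psi_0$ is the flat Kähler form. Let $\Psi\in C^\infty(M;\mathbf R)$ be such that $\omega=dd^c\Psi$ satisfies

$$\omega_0\le\omega\le K^2\omega_0\tag{3.1}$$

for some constant $K$. An admissible torus is called *special* for $\Psi$ if $\omega|_\Lambda=0$. For instance, $T$ is special for $\Psi_0$.

At each point choose $(1,0)$-forms $e_1,e_2$ with

$$\sigma=e_1\wedge e_2,\qquad\omega=\tfrac i2\,m_0\,(e_1\wedge\bar e_1+e_2\wedge\bar e_2),\qquad m_0>0.$$

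Define an almost complex structure $J$ by $e_1\circ J=-\bar e_2$ and $e_2\circ J=\bar e_1$. Then

$$\sigma(v,Jw)=\sum e_j(v)\overline{e_j(w)},\qquad\omega(v,Jw)=m_0\operatorname{Im}\sigma(v,w).\tag{3.2}$$

So $J$ does not depend on the choice of frame, and it is compatible with $\operatorname{Re}\sigma$. The forms $\operatorname{Im}\sigma$ and $\omega$ both vanish on a real plane precisely when that plane is a $J$-complex line. Hence special tori are $J$-holomorphic curves. On such a curve the Hodge star of the induced conformal structure satisfies

$$*e_1=\bar e_2 .\tag{3.3}$$

Where (3.1) holds, the flat metric is at most $K(|e_1|^2+|e_2|^2)$. So the flat area element of the curve is at most $K\sigma$.

**Lemma 3.1.** *Let $S$ be a compact piece of a special torus. Let $B$ be a ball of radius $r\le1$, centered on $S$ and disjoint from $\partial S$. If (3.1) holds along $S\cap B$, then $\int_{S\cap B}\sigma\ge r^2/(4K^2)$. If (3.1) holds along a special torus $\Lambda$, then $|\operatorname{Im}\rho|\le CK^2$ on $\Lambda$.*

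**Proof.** Let $a(r)=\int_{S\cap B}\sigma>0$. By Stokes' formula, $a(r)$ is at most the square of the length of $S\cap\partial B$. By the coarea formula, this length is at most $Ka'(r)$ for almost all $r$. Hence $(\sqrt a)'\ge1/(2K)$, which proves the first claim. Since $\Lambda$ is connected and $\int_\Lambda\sigma=4\pi^2$, its diameter is at most $CK^2$. Now use (1.1). #

**Proposition 3.2.** *Let $\Psi_z$ depend smoothly on $z$ in a closed disc and satisfy (3.1). Then there is a smooth family $\Lambda_z\in\mathcal L$ with $\Lambda_z$ special for $\Psi_z$.*

**Proof.** Consider the potentials $(1-\tau)\Psi_0+\tau\Psi_z$, $0\le\tau\le1$. Let $\mathcal S$ be the set of triples $(\tau,z,\Lambda)$ with $\Lambda$ special for this potential. We claim that $\mathcal S$ is a covering of the parameter space. That space is simply connected, so a section through $(0,0,T)$ then gives the result.

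The admissible tori near a special torus $\Lambda$ are the graphs $\Lambda_g$ of exact forms $dg$ in a Weinstein neighborhood for $\operatorname{Im}\sigma$. The map $g\mapsto\omega|_{\Lambda_g}$ takes values in the 2-forms of integral zero, since $\omega$ is exact. By (3.2), its linearization is $\pm d(m_0*dg)$. In Hölder spaces this is an isomorphism from functions modulo constants onto such forms. The implicit function theorem and elliptic regularity show that the projection from $\mathcal S$ is a local diffeomorphism.

It remains to see that the projection is proper. By Lemma 3.1 the tori stay in a compact subset of $M$, and they all have symplectic area $4\pi^2$. By Gromov's compactness theorem ([Gr], [Hu]), a subsequence converges to a stable $J$-holomorphic map of arithmetic genus one.

Since $\pi_2(M)=0$, every rational component of the limit is constant. The limit has positive area, so it has a component of genus one, and stability excludes any other component. The convergence is therefore smooth. The limit induces an isomorphism on $\pi_1$, so it is not a multiple cover. For simple curves in an almost complex 4-manifold, embeddedness is equivalent to equality in the adjunction formula [McSa, Appendix E], which is a homological condition. So the limit is embedded. Exactness of $\alpha$ passes to the limit, which is thus a special torus. #

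The next result makes the formal computation at the end of [MeSj1, section 7] rigorous for special tori.

**Proposition 3.3.** *In Proposition 3.2, assume that $\Psi(z,\rho)=\Psi_z(\rho)$ is plurisubharmonic in $(z,\rho)$. Then $E(z)=\int_{\Lambda_z}\Psi_z\,\sigma$ is subharmonic.*

**Proof.** We compute at $z=0$; any other point is treated in the same way. By Lemma 1.1, $\partial_{\bar z}\iota_z=\{f,\iota_z\}$ with $f=\frac12(f_1+if_2)$. Compose $\iota_z$ with the time one Hamilton flow of $g_1\operatorname{Re}z+g_2\operatorname{Im}z$, where $g_1,g_2$ are real and $g_1+ig_2=-2f(0,\cdot)$. After this change we may assume that $f(0,\cdot)=0$.

At $z=0$ we then have $\partial_{\bar z}\iota=0$ and $\partial_z\partial_{\bar z}\iota=\{g,\iota\}$, with $g=\partial_zf$. Consequently

$$\partial_z\partial_{\bar z}E=\int_T\operatorname{Levi}\Psi\,(1,\partial_z\iota)\,\sigma+2\operatorname{Re}\int_T dg\wedge\iota^*\partial\Psi_0^{\sharp},$$

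where $\Psi_0^\sharp=\Psi(0,\cdot)$. The first term is non-negative. The second vanishes by Stokes' formula, because $dd^c\Psi_0^\sharp$ restricts to zero on the special torus. #

## 4. A barrier along the curve.

Let $p$ vary in a small ball $\mathcal U\subset\mathcal P_0$. All constants in this section are uniform in $p\in\mathcal U$ and in the parameter $\varepsilon\in\,]0,1]$ introduced below. Put

$$t=\log\operatorname{dist}(\cdot,X).$$

Fix $t_0<0$ so negative that $\{t<t_0+1\}$ is a tubular neighborhood of $X$, with normal projection $\pi$.

A point of the tube outside $X$ can be written $\rho=m+e^tn$, where $m=\pi(\rho)$ and $n$ is a unit normal vector. Let $v$ be the unit tangent vector to $X$ at $m$ with $\sigma(n,v)=1$. Define 1-forms $\beta=\beta_1+i\beta_2$, $\beta_3$ and $\kappa$, with $\beta_1,\beta_2,\beta_3$ real, by

$$dm=\beta v,\qquad dn=i\beta_3n+\kappa v .$$

If $m(\zeta)$ is a local holomorphic parametrization of $X$, then $v=e^{i\phi}m'/|m'|$ and $n=(-\bar v_2,\bar v_1)$. One finds

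$$\beta=e^{-i\phi}|m'|\,d\zeta,\qquad\beta_3=-d\phi-d^c\log|m'|,\qquad\kappa=c\,\bar\beta,$$

where $c$ is a bounded function. We may assume that $e^t|c|\le1/2$. Let $K_X\in[-C,0]$ be the Gauss curvature of $X$ and $\nabla$ its Levi-Civita connection. Then

$$d\beta_3=K_X\,\beta_1\wedge\beta_2,\qquad\nabla v=-\beta_3\,iv.\tag{4.1}$$

With $\eta=\eta_1+i\eta_2=\beta+e^t\kappa$, we have $d\rho=e^t(dt+i\beta_3)n+\eta v$. So $dt+i\beta_3$ and $\eta$ are of type $(1,0)$, and $d^ct=\beta_3$. Furthermore

$$\begin{gathered}
\sigma=e^t(dt+i\beta_3)\wedge\eta,\qquad\omega_0=e^{2t}dt\wedge\beta_3+\eta_1\wedge\eta_2,\\
\eta_1\wedge\eta_2=(1-e^{2t}|c|^2)\,\beta_1\wedge\beta_2 .
\end{gathered}\tag{4.2}$$

Since $\sigma$ vanishes on $X$, a smooth primitive of $\sigma$ on the tube is

$$\lambda=\sigma(\rho-m,dm)+\tfrac12\sigma\big(\rho-m,d(\rho-m)\big)=e^t\big(\eta-\tfrac12e^t\kappa\big).\tag{4.3}$$

The form $\alpha-\operatorname{Im}\lambda$ is closed, and $\lambda$ vanishes on $X$. So for every loop $\gamma$ in the tube,

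$$\operatorname{per}_{\pi\gamma}(p)=\oint_\gamma(\alpha-\operatorname{Im}\lambda).\tag{4.4}$$

The following lemma expresses the absence of contractible closed geodesics on $X$.

**Lemma 4.1.** *Let $\gamma$ be a loop in the tube, disjoint from $X$, with $\pi\gamma$ contractible in $X$ and $\oint_\gamma|\beta_1|\le R$. Then*

$$\Big|\oint_\gamma\beta_1\Big|\le C_RY^2,\qquad Y=\oint_\gamma\big(|\beta_2|+|\beta_3|\big).$$

**Proof.** We may assume that $Y\le1$. Lift $\pi\gamma$ to a closed curve in the universal cover of $X$, which is a Cartan–Hadamard surface. From the initial point, follow the geodesic in the direction $-v$ for a distance $R+2$, and let $r$ be the distance to the point reached. Along the loop $r\ge1$, so the Hessian of $r$ is bounded there.

Let $\varphi$ be the angle from $\nabla r$ to $v$; initially $\varphi=0$. The component of $dm$ orthogonal to $\nabla r$ is $\beta_1\sin\varphi+\beta_2\cos\varphi$. By (4.1),

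$$|d\varphi|\le|\beta_3|+C\big(|\varphi||\beta_1|+|\beta_2|\big).$$

Gronwall's lemma gives $|\varphi|\le C_RY$. Since $0=\oint dr=\oint(\beta_1\cos\varphi-\beta_2\sin\varphi)$, we get $|\oint\beta_1|\le R\max\varphi^2+Y\max|\varphi|$. #

We now define the barrier. Let $\chi$ be smooth and decreasing, with $\chi=1$ on $]-\infty,t_0-1]$ and $\chi=0$ on $[t_0,\infty[$. Put

$$F(t)=\frac{\chi(t)}{(e^{2t}+\varepsilon^2)^{1/2}},\qquad\psi(t)=\int_t^\infty F(s)\,ds\ge0,$$

$$\Psi_{p,\varepsilon}=\Psi_0+\psi(t)+\varepsilon^{-1}\log|p|.\tag{4.5}$$

Near $X$, the function $\psi(t)+t/\varepsilon$ is a smooth function of $e^{2t}=|\rho-m|^2$, and $\log|p|-t$ is smooth. So $\Psi_{p,\varepsilon}$ is smooth in $(p,\rho)$.

It is also plurisubharmonic in $(p,\rho)$. Indeed, the set $\{(p,\rho);\,p(\rho)\ne0\}$ is pseudoconvex. By Hartogs' theorem, $-\log$ of the distance to its boundary in any fixed complex $\rho$-direction is plurisubharmonic. The function $-t$ is the supremum of these, and $\psi$ is a convex increasing function of $-t$.

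Outside the tube, $\omega=dd^c\Psi_{p,\varepsilon}$ equals $\omega_0$. Inside, (4.1) and (4.2) give

$$\omega=a_1\,dt\wedge\beta_3+a_2\,\eta_1\wedge\eta_2,\qquad a_1=e^{2t}-F',\qquad a_2=1+\frac{F\,|K_X|}{1-e^{2t}|c|^2}.$$

In particular

$$\omega_0\le\omega\le C\big(\varepsilon+\min(1,e^t)\big)^{-3}\omega_0,\tag{4.6}$$

so Proposition 3.2 applies. The ratio $\nu=(a_2/a_1)^{1/2}$ satisfies

$$\nu^{-1}\le Ce^{-t/2}\ \text{ for }t\le t_0,\qquad\nu\le C\ \text{ for }\log\varepsilon\le t\le t_0-1.\tag{4.7}$$

In section 3 we can take $e_1=(e^t/\nu)^{1/2}(dt+i\beta_3)$ and $e_2=(e^t\nu)^{1/2}\eta$. Then (3.3) shows that on a special torus

$$*dt=\nu\eta_1,\qquad*\beta_3=-\nu\eta_2,\qquad\sigma=e^t\nu^{-1}\big(|dt|^2+|\beta_3|^2\big)dS.\tag{4.8}$$

Here the norms and the area element $dS$ are taken in any metric in the conformal class of the torus.

**Proposition 4.2.** *There is a finite set $\mathcal F\subset H_1(X,\mathbf Z)\setminus\{0\}$ with the following property. Let $p\in\mathcal U$, and let $\Lambda$ be special for $\Psi_{p,\varepsilon}$. Put*

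$$\delta(p)=\min\Big(1,\min_{\gamma\in\mathcal F}|\operatorname{per}_\gamma(p)|\Big),\qquad d=\varepsilon+\min\big(1,\operatorname{dist}(\Lambda,X)\big),$$

*and $A(s)=\int_{\Lambda\cap\{t<s\}}\sigma$. Then*

$$A(s)\le Ce^s,\tag{4.9}$$

$$\delta(p)\le C\,d^{1/2},\tag{4.10}$$

$$C^{-1}\log(1/d)-C\le\int_\Lambda\psi(t)\,\sigma\le C\log(1/d)+C.\tag{4.11}$$

**Proof.** *1) A monotonicity formula.* Let $s\le t_0$ be a regular value of $t|_\Lambda$. Orient the slice $\Lambda\cap\{t=s\}$ as the boundary of $\{t<s\}$, and let $dl$ be its arc length. By (4.8), on the slice $\eta_1=\nu^{-1}|dt|\,dl>0$. Put

$$L(s)=\oint\eta_1,\qquad B(s)=\oint\nu^{-1}|\beta_3|^2|dt|^{-1}dl .$$

For a component $\gamma$ of the slice, write $L_\gamma=\oint_\gamma\eta_1>0$. The Cauchy–Schwarz inequality and (4.8) give

$$\oint_\gamma|\eta_2|\le(L_\gamma B)^{1/2},\qquad\oint_\gamma|\beta_3|\le\big(\max_\gamma\nu\big)(L_\gamma B)^{1/2}.\tag{4.12}$$

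The same inequalities hold for the whole slice, with $L$ in place of $L_\gamma$. By Stokes' formula and (4.3),

$$|e^{-s}A(s)-L(s)|\le Ce^s(L+B).\tag{4.13}$$

By the coarea formula, $dA\ge e^s(L+B)\,ds$ in the sense of measures. Hence

$$d(e^{-s}A)\ge\big(B-Ce^s(L+B)\big)ds,\qquad\int_{-\infty}^{t_0}e^s(L+B)\,ds\le4\pi^2 .$$

Integration yields

$$e^{-s}A(s)+\int_s^{t_0}B\le C,\qquad s\le t_0.\tag{4.14}$$

This proves (4.9).

Call a regular value $s\in[\log\varepsilon,t_0-2]$ *good* if $B(s)+e^s\le c_0$. The small constant $c_0$ is fixed in the course of the proof. By (4.14), the levels in $[\log\varepsilon,t_0]$ that are not good form a set of bounded measure. At a good level, $L\le C$ by (4.13) and (4.14).

*2) Loops at good levels are not contractible.* Let $\gamma$ be a component of the slice at a good level $s$. By (4.7) and (4.12),

$$\oint_\gamma\big(|\beta|+|dn|\big)\le CL_\gamma^{1/2},\qquad\oint_\gamma\big(|\beta_2|+|\beta_3|\big)\le CL_\gamma^{1/2}(B^{1/2}+e^s).\tag{4.15}$$

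Since $n$ describes a closed curve in $\mathbf C^2$, the integral $\oint_\gamma\kappa=\oint_\gamma\sigma(n,dn)$ is bounded by the square of the length of that curve. Thus $L_\gamma=\oint_\gamma\beta_1+\mathcal O(e^sL_\gamma)$. If $\pi\gamma$ were contractible in $X$, Lemma 4.1 would give $L_\gamma\le C(B+e^s)L_\gamma$. This is impossible when $c_0$ is small.

So $\pi\gamma$ is non-contractible and has bounded length. It belongs to a fixed finite set $\mathcal G$ of free homotopy classes. Its length is also bounded from below. By (4.15) and (4.13),

$$A(s)\ge e^s/C\quad\text{at every good level with non-empty slice.}\tag{4.16}$$

*3) Such a loop forces a small period.* We show that $\delta(p)\le Ce^{s/2}$, for a suitable $\mathcal F$. First put into $\mathcal F$ the non-zero homology classes of the elements of $\mathcal G$. Since $\alpha|_\Lambda$ is exact, (4.4) gives $|\operatorname{per}_{\pi\gamma}(p)|\le Ce^s$. This settles the case where $\pi\gamma$ is not homologous to zero.

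Suppose that $\pi\gamma$ is homologous to zero in $X$. Then $\gamma$ is homologous to zero in $M$, hence in $\Lambda$. It therefore divides $\Lambda$ into a disc $D$ and a one-holed torus $D'$. It also bounds a 2-chain in the tube, on which $\sigma$ has integral $\oint_\gamma\lambda=\mathcal O(e^s)$. The integral of $\sigma$ over any 2-cycle in $M$ lies in $4\pi^2\mathbf Z$. Hence one of $D$, $D'$ has symplectic area $\mathcal O(e^s)$.

By (4.6) and Lemma 3.1, a piece of $\Lambda$ bounded by $\gamma$ that reaches the level $t_0-1$ has area bounded from below. So for small $c_0$ the small piece lies in the tube. It cannot be $D$, because $\pi\gamma$ is not contractible. Thus $D'$ lies in the tube, and $\int_{D'}\sigma\le Ce^s$.

Choose standard generators $a,b$ of $\pi_1(D')$ that are homologous in $M$ to the $\xi$-circle and the $x$-circle respectively. Then $\pi\gamma$ is freely homotopic to the commutator of $\pi a$ and $\pi b$, or to its inverse. For the free group $\Pi=\pi_1(X)$, the commutator induces an isomorphism

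$$\textstyle\bigwedge^2H_1(X,\mathbf Z)\simeq[\Pi,\Pi]/[\Pi,[\Pi,\Pi]].$$

So $[\pi a]\wedge[\pi b]$ is determined up to sign by the class of $\pi\gamma$ in $\mathcal G$. Contraction with $d\operatorname{Re}x/2\pi$ then determines $\pm[\pi a]$. This class is non-zero, since its image in $H_1(M)$ is non-zero. We add the finitely many classes obtained in this way to $\mathcal F$.

It remains to estimate $\operatorname{per}_{\pi a}(p)=-\oint_a\operatorname{Im}\lambda$. The form $\operatorname{Im}\lambda$ is closed on $D'$, so it has a primitive $g=\mathcal O(e^s)$ along $\gamma$. Extend it over $D$ as an exact form, and apply Riemann's bilinear relation on $\Lambda$:

$$2\pi\Big|\oint_a\operatorname{Im}\lambda\Big|\le\Big|\int_{D'}\operatorname{Im}\lambda\wedge d\operatorname{Re}x\Big|+\Big|\oint_\gamma g\,d\operatorname{Re}x\Big|.$$

The last term is $\mathcal O(e^s)$. We have $|\lambda|\le Ce^t|\eta|$ and $|d\rho|\le|\eta|+e^t|dt+i\beta_3|$. So (4.8) and (4.7) give

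$$|\operatorname{Im}\lambda\wedge d\operatorname{Re}x|\le C(\nu^{-1}+e^t)\,\sigma\le Ce^{-t/2}\sigma .$$

The integral over $\{t<s\}$ is $\mathcal O(e^{s/2})$ by (4.9). The integral over $D'\cap\{t\ge s\}$ is $\mathcal O(e^{s/2})$ because $D'$ has area $\mathcal O(e^s)$. Hence $\delta(p)\le Ce^{s/2}$ in this case too.

*4) End of the proof.* The torus $\Lambda$ is connected. It is not contained in the tube, where $\sigma$ is exact. So it meets every level in $[\log d,t_0]$. Unless $d\ge1/C$, in which case (4.10) is trivial, there is a good level in $[\log d,\log d+C]$. Step 3 then gives (4.10).

Finally, $\int_\Lambda\psi(t)\sigma=\int F(s)A(s)\,ds$, and $A(s)=0$ when $e^s<\operatorname{dist}(\Lambda,X)$. The upper bound in (4.11) follows from (4.9), and the lower bound from (4.16). #

## 5. Solution of the variational problem.

**Theorem 5.1.** *Every point of $\mathcal P_0$ has a neighborhood $\mathcal U$ and a finite set $\mathcal F$ of non-zero homology classes with the following property. If $p\in\mathcal U$ and $\operatorname{per}_\gamma(p)\ne0$ for all $\gamma\in\mathcal F$, then $p$ has no zeros on some $\Lambda\in\mathcal L$. This $\Lambda$ minimizes $I(\cdot,p)$ over $\mathcal L$, and*

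$$\log|\det P|=(2\pi h)^{-1}I(\Lambda,p)+\mathcal O(1).$$

*In particular, this holds for all non-resonant $p$.*

*The function $\mathcal I$ is continuous and plurisubharmonic on $\mathcal P_0$, and $2\pi h\log|\det P|\to\mathcal I$ in $L^1_{\rm loc}(\mathcal P_0)$.*

**Proof.** Let $\Lambda\in\mathcal L$ be special for $\Psi_{p,\varepsilon}$, as provided by Proposition 3.2. If $\delta(p)>0$ and $C\varepsilon^{1/2}<\delta(p)$, then (4.10) shows that $\operatorname{dist}(\Lambda,X)>0$. Corollary 2.2 gives the remaining claims of the first part.

Keep this $p$ and $\Lambda$, and let $q\in\mathcal P$ be close to $p$. We have $|q(\rho)-p(\rho)|\le C\|q-p\|\varrho(\rho)$. By (1.2) and (4.9),

$$\mathcal I(q)\le I(\Lambda,p)+\int_\Lambda\log\Big(1+\frac{C\|q-p\|}{\min(1,e^t)}\Big)\sigma\le\mathcal I(p)+C\|q-p\|\log\frac1{\|q-p\|}.$$

The function $\mathcal I$ is upper semicontinuous, being an infimum of such functions. By Lemma 1.2, the symbols with $\delta>0$ are dense. So the inequality between the outer terms extends to all nearby $p,q\in\mathcal U$, and $\mathcal I$ is continuous.

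The functions $2\pi h\log|\det P|$ are plurisubharmonic in $p$ and locally uniformly bounded from above. They converge to $\mathcal I$ almost everywhere. By the compactness theorem for subharmonic functions [Hö, Theorem 3.2.12], they converge in $L^1_{\rm loc}$. Hence $\mathcal I$ is plurisubharmonic. #

The vanishing of a period is not always an actual obstruction. The next proposition identifies the cases where it is.

**Proposition 5.2.** *Let $p_z=p+zq$, $|z|\le r$, be a disc in $\mathcal U$ on which none of the functions $\operatorname{per}_\gamma$, $\gamma\in\mathcal F$, vanishes identically. If $\mathcal I(p_z)$ is harmonic in $z$, then $p$ has no zeros on some $\Lambda\in\mathcal L$.*

**Proof.** For each $\varepsilon$, let $\Lambda_z$ be a smooth family of special tori for $\Psi_{p_z,\varepsilon}$. By Proposition 3.3 and the hypothesis, the function

$$\begin{aligned}
D_\varepsilon(z)&=\int_{\Lambda_z}\Psi_{p_z,\varepsilon}\,\sigma-\varepsilon^{-1}\mathcal I(p_z)\\
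&=\int_{\Lambda_z}\big(\Psi_0+\psi(t)\big)\sigma+\varepsilon^{-1}\big(I(\Lambda_z,p_z)-\mathcal I(p_z)\big)
\end{aligned}\tag{5.1}$$

is subharmonic. Both terms in the last line are non-negative.

By (4.6) and Lemma 3.1, $|\operatorname{Im}\rho|\le Cd^{-3}$ on $\Lambda_z$. With (4.11), this bounds the first term by $Cd^{-6}$. If $\Lambda_z$ avoids $X_{p_z}$, the second term vanishes by Corollary 2.2. Otherwise $d=\varepsilon$, and the second term is at most $Cd^{-4}$, since $\log|p_z|\le C(1+|\operatorname{Im}\rho|)$. So (4.10) gives

$$0\le D_\varepsilon(z)\le C\,\delta(p_z)^{-12},$$

with $C$ independent of $\varepsilon$.

We now apply Domar's theorem [Dom]. It states that the subharmonic minorants of a measurable function $H\geq 0$ on a plane domain are locally uniformly bounded from above, provided that $(\log^+H)^2$ is locally integrable. This condition holds here, because the periods are real analytic and not identically zero. Hence $D_\varepsilon(0)\le C$ for all $\varepsilon$.

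By (5.1) and the lower bound in (4.11), we get $d\ge1/C$ at $z=0$. For $\varepsilon<1/C$, this means that $\Lambda_0$ is disjoint from $X_p$. #

**Theorem 5.3.** *For every $p\in\mathcal P_0$ the following are equivalent.*

*(a) There is a $\Lambda\in\mathcal L$ on which $p$ has no zeros.*

*(b) There is a neighborhood of $p$ in $\mathcal P$ such that, for all large $N$, the operator $q(x,hD)$ is invertible for every $q$ in that neighborhood.*

*(c) The same holds for infinitely many $N$.*

*(d) $\mathcal I$ is pluriharmonic near $p$.*

**Proof.** Corollary 2.2 shows that (a) implies (b), and (b) clearly implies (c).

Assume (c). For the values of $N$ in question, the functions $q\mapsto2\pi h\log|\det q(x,hD)|$ are pluriharmonic near $p$. So is their $L^1_{\rm loc}$ limit $\mathcal I$, which is continuous. This is (d).

Assume (d). By Lemma 1.2, we can choose $q$ with $d\operatorname{per}_\gamma(q)\ne0$ at $p$ for all $\gamma\in\mathcal F$. Proposition 5.2 gives (a). #

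## 6. The limiting spectrum.

Assume that $0\in Q$, which can be arranged by working with the Newton polygon of $p-z$. For $p\in\mathcal P_0$, the set $Z=\{z;\,p-z\notin\mathcal P_0\}$ is finite. Let $\Sigma$ be the compact set (0.4).

**Theorem 6.1.** *Let $p$ be non-resonant.*

*(i) The measures $N^{-1}\sum_{z\in\operatorname{Spec}P}\delta_z$, with eigenvalues counted with multiplicity, converge weakly to*

$$\mu=(8\pi^3)^{-1}\Delta_z\,\mathcal I(p-z).$$

*(ii) Every neighborhood of $\Sigma$ contains $\operatorname{Spec}P$ for large $N$, and*

$$\operatorname{supp}\mu\subset\Sigma\subset\operatorname{supp}\mu\cup Z .$$

*(iii) Near each point outside $Z$, the set $\Sigma$ is contained in a finite union of analytic arcs. Except at isolated points, each arc locally carries a class $\gamma\in H_1(X_{p-z},\mathbf Z)$, possibly zero, such that along the arc*

$$\operatorname{per}_\gamma(p-z)=0,\qquad d\mu=\frac1{4\pi^2}\Big|\oint_\gamma\theta\Big|\,|dz|.\tag{6.1}$$

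For real symbols, $|\oint_\gamma\theta|$ would be the period of a closed trajectory. Thus (6.1) is the complex form of the Bohr–Sommerfeld density.

**Proof.** Let $\gamma\ne0$. The harmonic function $z\mapsto\operatorname{per}_\gamma(p-z)$ can be continued along a path in $\mathbf C\setminus Z$ to $z=0$, where it does not vanish. So it is not identically zero. By Theorem 5.1, $\Sigma\setminus Z$ is locally contained in the zero sets of finitely many such functions. This proves the first assertion of (iii), and shows that $\Sigma$ has measure zero.

By Corollary 2.2, each $z\notin\Sigma$ has a neighborhood that is free of eigenvalues for large $N$. In that neighborhood, $2\pi h\log|\det(P-z)|\to\mathcal I(p-z)$. As in Theorem 5.1, this implies convergence in $L^1_{\rm loc}(\mathbf C)$. Applying the Laplacian gives (i). Since the spectra are uniformly bounded, we also obtain all of (ii) except the last inclusion.

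If $z\notin\operatorname{supp}\mu\cup Z$, then $\mathcal I(p-\cdot)$ is continuous and weakly harmonic near $z$, hence harmonic. Proposition 5.2 gives $z\notin\Sigma$. This completes the proof of (ii).

To prove (6.1), consider on $M\setminus X_{p-z}$ the 2-form

$$\Theta_z=\log|p-z|\,\operatorname{Re}\sigma+d\arg(p-z)\wedge\alpha .$$

It is closed, because $d\Theta_z=\operatorname{Re}(d\log(p-z)\wedge\sigma)=0$. If $\Lambda\in\mathcal L$ avoids the curve, then $\int_\Lambda\Theta_z=I(\Lambda,p-z)$, since $\alpha|_\Lambda$ is exact.

Take a small disc which the arcs meet in a single smooth curve, dividing it into two parts. On each part, $\mathcal I(p-z)$ is harmonic. Near one point of the part it equals the integral of $\Theta_z$ over a minimizing torus $\Lambda_\pm$. The classes $[\Lambda_\pm]\in H_2(M\setminus X_{p-z})$ can be continued over the whole disc, and the integrals of $\Theta_z$ over them are harmonic in $z$. They therefore agree with $\mathcal I(p-z)$ on the respective parts.

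The two classes have the same image in $H_2(M)$. By Leray's exact sequence, their difference is the tube over some $\gamma\in H_1(X_{p-z},\mathbf Z)$. Letting the radius of the tube tend to zero, we see that the two integrals differ by $\pm2\pi\operatorname{per}_\gamma(p-z)$.

Since $\mathcal I$ is continuous, this period vanishes on the arc. The Laplacian of $\mathcal I(p-z)$ is non-negative and is given by the jump of the normal derivative. By the formula for $d\operatorname{per}_\gamma$ in Lemma 1.2, the size of this jump is

$$2\pi|\nabla\operatorname{per}_\gamma|=2\pi\Big|\oint_\gamma\theta\Big|.$$

This gives (6.1). #

## 7. An example.

Let $p=c_1e^{ix}+c_2e^{i\xi}$ with $c_1c_2\ne0$, and let $Q$ be the standard triangle. Then $p-z$ is non-degenerate for $z\ne0$. The $q$-binomial formula gives $P^N=c_1^N+c_2^N$, and $P$ is conjugate to $e^{ih}P$. Hence

$$\det(z-P)=z^N-c_1^N-c_2^N .$$

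By Theorem 5.1,

$$\mathcal I(p-z)=4\pi^2\log\max(|z|,|c_1|,|c_2|),\qquad z\neq0 .$$

By Theorem 5.3, a deformation on which $p\ne z$ exists exactly when one of the three moduli is strictly larger than the other two. For the real torus to avoid the curve, one modulus must exceed the *sum* of the other two. If $|c_1|>|c_2|$, then $p(T)$ is an annulus, while $\Sigma$ is the circle $|z|=|c_1|$.

Now take $c_1=1$ and $c_2=-1$. The period around one puncture of $X_{p-z}$ then vanishes for every $z$, and $\Sigma$ is the closed unit disc. The matrix $P$ is nilpotent for odd $N$, while for even $N$ its eigenvalues lie on the circle of radius $2^{1/N}$. The eigenvalue distribution has no limit. So the conclusion of Theorem 6.1 can fail for resonant symbols.

## References

[ChZw] T. Christiansen, M. Zworski, *Probabilistic Weyl laws for quantized tori*, Comm. Math. Phys. 299 (2010), 305–334.

[DeLe] A. Deleporte, Y. Le Floch, *Regular Bohr–Sommerfeld rules for non-self-adjoint Berezin–Toeplitz operators and complex Lagrangian states*, arXiv:2504.00965.

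[Dom] Y. Domar, *On the existence of a largest subharmonic minorant of a given function*, Ark. Mat. 3 (1957), 429–440.

[Don] S.K. Donaldson, *Moment maps and diffeomorphisms*, Asian J. Math. 3 (1999), 1–15.

[ElGiHo] Y. Eliashberg, A. Givental, H. Hofer, *Introduction to symplectic field theory*, Geom. Funct. Anal., Special Volume (2000), 560–673.

[Gr] M. Gromov, *Pseudo holomorphic curves in symplectic manifolds*, Invent. Math. 82 (1985), 307–347.

[HaSj] M. Hager, J. Sjöstrand, *Eigenvalue asymptotics for randomly perturbed non-selfadjoint operators*, Math. Ann. 342 (2008), 177–243.

[HiSj] M. Hitrik, J. Sjöstrand, *Non-selfadjoint perturbations of selfadjoint operators in 2 dimensions I*, Ann. Henri Poincaré 5 (2004), 1–73.

[Ho] H. Hofer, *Pseudoholomorphic curves in symplectizations with applications to the Weinstein conjecture in dimension three*, Invent. Math. 114 (1993), 515–563.

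[Hö] L. Hörmander, *Notions of convexity*, Birkhäuser, 1994.

[Hu] C. Hummel, *Gromov's compactness theorem for pseudo-holomorphic curves*, Birkhäuser, 1997.

[Kh] A.G. Khovanskii, *Newton polyhedra and toroidal varieties*, Funct. Anal. Appl. 11 (1977), 289–296, and *Newton polyhedra and the genus of complete intersections*, ibid. 12 (1978), 38–46.

[KlOl] F. Klopp, I. Oltman, *The spectrum of the discrete Mathieu operator with nonreal coupling*, arXiv:2610.27487.

[McL] R.C. McLean, *Deformations of calibrated submanifolds*, Comm. Anal. Geom. 6 (1998), 705–747.

[McSa] D. McDuff, D. Salamon, *J-holomorphic curves and symplectic topology*, 2nd ed., Amer. Math. Soc., 2012.

[MeSj1] A. Melin, J. Sjöstrand, *Determinants of pseudodifferential operators and complex deformations of phase space*, Methods Appl. Anal. 9 (2002), 177–237; arXiv:math/0111292.

[MeSj2] A. Melin, J. Sjöstrand, *Bohr–Sommerfeld quantization condition for non-selfadjoint operators in dimension 2*, Astérisque 284 (2003), 181–244.

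[Re] N. Réguer, *Eigenvalues of non self-adjoint Toeplitz operators near an elliptic critical value with analytic regularity*, arXiv:2603.15090.

[Ro] O. Rouby, *Bohr–Sommerfeld quantization conditions for non-selfadjoint perturbations of selfadjoint operators in dimension one*, Int. Math. Res. Not. (2018), 2156–2207.

[Sh] B. Shapiro, *The enigma of locally Toeplitz matrices. I. Discrete Schrödinger operators with complex potential*, arXiv:2611.09301.

[So] J.P. Solomon, *The Calabi homomorphism, Lagrangian paths and special Lagrangians*, Math. Ann. 357 (2013), 1389–1424.
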